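# Limits of iterated multiplicative random graphs: the intrinsic geometry of critical hierarchical percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study long-range percolation on the hierarchical lattice with $N=L^d$ children per block and connection rates decaying like $\|u-v\|^{-d-\alpha}$. This inhomogeneous random graph is obtained by iterating the multiplicative graph, and it is not mean-field when $d/3<\alpha<d$. For every value of $\alpha/d$ in this range and all large $N$, we prove that the critical components, equipped with their graph distance, converge in the Gromov–Hausdorff–Prokhorov sense to compact measured metric spaces. The limit does not depend on the law of the vertex weights. We also prove that the chemical distance exponent exists, and we find its asymptotic value as $N\to\infty$. The main step shows that distances are asymptotically determined by the way large components merge at the top few scales.

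## 1. Introduction

**Motivation and model.** Aldous [3] and Aldous and Limic [4] determined the limits of the component masses of critical multiplicative graphs. The geometry of the components was then obtained in [2] for Erdős–Rényi graphs, in [6] for power-law weights, and by Broutin, Duquesne and Wang [8] in the general regime of [4]. All these limits are real trees with finitely many pairs of points identified, a feature of mean-field models. We ask whether a critical random graph with independent edges still has a metric scaling limit below its upper critical dimension.

Fix integers $L\ge2$ and $d\ge1$, and let $0<\alpha<d$. Set $N=L^d$ and $a=\alpha/d$. The vertices are the finitely supported sequences with entries in $\{0,\dots,N-1\}$. An *$n$-block* is a maximal set of vertices that agree after the $n$-th entry. It is the union of $N$ blocks of level $n-1$, its *children*.

The vertices carry i.i.d. weights $w_u\in[1/K,K]$ with $\mathbf E[w_u^2]=1$. The case $w\equiv1$ is the usual model. For each $n\ge1$, two distinct vertices of a common $n$-block are joined by a Poisson number of *edges of level $n$*, with mean
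$$\beta\,w_uw_v\,N^{-(1+a)n}.$$
If $\|u-v\|=L^n$ when the smallest common block has level $n$, the total rate is a constant multiple of $\beta w_uw_v\|u-v\|^{-d-\alpha}$.

Let $\beta_c$ be the threshold for the existence of an infinite component. Let $G_n$ be the graph formed on the $n$-block of the origin by the edges of level at most $n$. Given the components in the children, the edges of level $n+1$ form a multiplicative graph on these components. Hutchcroft [14] showed that for $a>1/3$ the largest critical components have volume of order $N^{(1+a)n/2}$ and that the exponents are not mean-field.

**Overview of the results.** For $a\in(1/3,1)$ and $N$ large, the rescaled components of $G_n$ at $\beta_c$ converge as measured metric spaces (Theorem 2.4). Their distances grow by an asymptotically constant factor $\rho$ per level (Theorem 2.3).

The proof starts from the fact that, for large $N$, each level is a barely supercritical multiplicative graph. A typical geodesic crosses about $N^{(1-a)/2}$ components of the previous level, so the lengths of the crossings average out. We turn this into a contraction: if two normalised metrics are defined on the same components, one level of gluing at least halves their difference in a weighted $L^p$ norm.

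We apply this to the graph distance and to the metric that gives length one to every component of level $n-k$. The two agree up to an error of order $2^{-k}$ (Theorem 2.2). The second metric involves only the masses at level $n-k$ and the edges above that level. Its convergence therefore follows from the convergence of the masses, which we prove first.

**Discussion.** Our results cover the whole low-dimensional range of $\alpha/d$, but they require $L^d$ to be large in terms of $\alpha/d$ and $K$. Small values of $L^d$ are not treated. We show that the ratio of consecutive normalising constants tends to $\rho$, but not that these constants are equivalent to a multiple of $\rho^n$.

**Organisation of the paper.** Section 2 states the results and relates them to earlier work. Section 3 studies one multiplicative step. Section 4 proves the convergence of the masses. Section 5 contains the estimates on distances, and Section 6 proves the limit theorems.

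## 2. Main results

**Notation.** Fix $a\in(1/3,1)$, $K\ge1$ and an even integer $p\ge 40/(1-a)$. Set
$$\Lambda=N^{(1+a)/2},\quad \eta=\frac{\Lambda}{N},\quad \delta=\frac1{\eta^3N},\quad \theta=(\eta+\delta)^{1/10},\quad \ell=\log N .$$
Both $\eta$ and $\delta$ are negative powers of $N$. We often use $\Lambda^{-1}=\eta^2\delta$ and $N/\Lambda^2=\eta\delta$.

**Throughout the paper, $N\ge N_0(a,K)$ is sufficiently large.** The constants $c,C$ and those implicit in $O(\cdot)$ depend only on $a,K,p$. A quantity is *negligible* if it is $O(N^{-r})$ for every $r$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability.

### 2.1. Convergence of the masses

Put $t=\beta N^{-a}$. At level $n$, give the vertex $u$ the mass $m_u=\sqrt t\,w_u/\Lambda^n$. Let $X_n$ be the decreasing sequence of the masses of the components of $G_n$, and let $\mu_n$ be its law.

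Edges of level $n+1$ join $u$ and $v$ at rate $m_um_v/N$. Hence $\mu_{n+1}=\mathscr R\mu_n$, where $\mathscr R\mu$ is obtained as follows. Take $N$ independent samples of $\mu$, join masses $x$ and $y$ with probability $1-e^{-xy/N}$, and divide the component masses by $\Lambda$.

**Proposition 2.1.** *At $\beta=\beta_c$, the laws $\mu_n$ converge weakly on $\ell^2_\downarrow$ to a law $\mu_*$ that does not depend on the law of the weights.*

**Proof.** See Section 4.3. ∎

### 2.2. Convergence of the distances

From now on $\beta=\beta_c$, except in Section 4.1. A *kernel* at level $n$ is a real function $g(u,v)$ of pairs in the same component of $G_n$, which may depend on $G_n$ and its weights. Set
$$\langle g\rangle=\sum_{u\leftrightarrow v}m_um_v\,g(u,v),\qquad \bar g=\frac{\mathbf E\langle g\rangle}{\mathbf E\langle 1\rangle}.$$
We call $\bar g$ the *mean* of $g$.

For $j\le n$, let $D_{n,j}(u,v)$ be one plus the distance from $u$ to $v$ in the graph obtained from $G_n$ by contracting the components of level $j$. Let $\lambda_{n,j}$ be its mean. Thus $D_{n,0}$ is one plus the graph distance $d_{\rm gr}$. We write $\lambda_n=\lambda_{n,0}$.

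**Theorem 2.2.** *For all $0\le k\le n$,*
$$\mathbf E\Big\langle\Big|\frac{D_{n,0}}{\lambda_n}-\frac{D_{n,n-k}}{\lambda_{n,n-k}}\Big|^p\Big\rangle^{1/p}\le 2\ell^{10}\,2^{-k},$$
*where the power $1/p$ applies to the expectation.*

**Proof.** See Section 5.4. ∎

**Theorem 2.3.** *The ratio $\lambda_{n+1}/\lambda_n$ converges to a constant $\rho$ that does not depend on the law of the weights, and*
$$\tfrac12N^{(1-a)/2}\le\rho\le(\log N)^{10}N^{(1-a)/2}.$$

**Proof.** See Section 6.3. ∎

Thus $\lambda_n=L^{(d_{\min}+o(1))n}$ with $d_{\min}=\log\rho/\log L$, and $d_{\min}/d\to(1-a)/2$ as $N\to\infty$. Moreover $\rho^2/\Lambda\le\ell^{20}\delta<1$. So distances are exponentially smaller than the square root of the volume, which is their order in the Erdős–Rényi class.

### 2.3. Convergence of the graphs

Let $\mathcal C^n_1,\mathcal C^n_2,\dots$ be the components of $G_n$ in decreasing order of mass, completed by one-point spaces of zero mass. Let $\mathbf m^n_i$ be the mass measure on $\mathcal C^n_i$. Let $\mathbb G$ be the space of compact measured metric spaces, with the Gromov–Hausdorff–Prokhorov topology [1].

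**Theorem 2.4.** *At $\beta=\beta_c$,*
$$\big((\mathcal C_i^n,\ \lambda_n^{-1}d_{\rm gr},\ \mathbf m_i^n)\big)_{i\ge1}\ \longrightarrow\ \big((\mathbf G_i,\mathrm d_i,\mathbf m_i)\big)_{i\ge1}$$
*weakly on $\mathbb G^{\mathbb N^*}$ with the product topology. The law of the limit depends only on $N$ and $a$. Almost surely, every $\mathbf m_i$ is non-zero, has no atom and has full support.*

**Proof.** See Section 6.3. ∎

### 2.4. Connections with previous results

**Hierarchical and long-range percolation.** The map $\mathscr R$ was introduced by Hutchcroft [14], who proved tightness of the masses and conjectured their convergence in Section 7.2 of that paper. Proposition 2.1 is the large-$N$ case of this conjecture, and it serves here as an input. Volume estimates on $\mathbb Z^d$ are in [15]. Chatterjee, Maniyar and Sen [9] obtain Erdős–Rényi metric limits on the hierarchical lattice for more slowly decaying rates. Dawson and Gorostiza [10] used nested giant components to study percolation as $N\to\infty$. To our knowledge, neither a metric limit nor the existence of $d_{\min}$ was known for this model when $\alpha>d/3$.

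**Other non-mean-field metrics.** The intrinsic metric of planar critical percolation is treated in [11]. For the diamond lattice and other graphs built by edge substitution, see [13, 19]. There the percolation recursion acts on a single probability, whereas $\mathscr R$ acts on laws on $\ell^2_\downarrow$.

**Borrowed ideas.** The coding in Section 3.2 is the exploration process of [4] and [8]; see also [18]. Tuning the critical point by nested intervals goes back to Bleher and Sinai [7]. Section 4.2 combines Lindeberg's replacement with smooth test functions, as in the contraction method [20]. Lemma 6.1 is in the spirit of the Feller properties of [3, 21]. The use of a lower bound on the mass of balls follows [5].

## 3. Preliminary results on one multiplicative step

### 3.1. Configurations and environments

A *configuration* is a finite sequence $x$ of nonnegative numbers, called particles. Set
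$$S_r(x)=\sum_i x_i^r,\qquad M_x(h)=\sum_i x_i(1-e^{-hx_i}),\qquad \Phi(x)=1+\sup_{h\ge1}\big(M_x(h)-\sqrt h\big).$$
The function $\Phi$ is nondecreasing in each entry, and $\Phi(x)\ge M_x(1)\ge0$. Since $1-e^{-y}\ge\frac12\min(1,y)$, for $r\ge2$ and $h\ge1$ we have
$$\sum_i\min(x_i,x_i^2)\le2\Phi,\qquad S_r\le(1+2\Phi)^r,\qquad \sum_{x_i\le1/h}x_i^2\le\frac{2(\Phi+\sqrt h)}h.\tag{3.1}$$
In particular, the sets $\{\Phi\le C\}$ are relatively compact in $\ell^2_\downarrow$.

Let the $E_i$ be independent standard exponential variables, and put
$$U_x(H)=\sum_ix_i\mathbf 1_{\{E_i\le Hx_i\}}.$$
Its mean is $M_x(H)$. Bounding the contribution of the particles larger than $1$ by their sum gives
$$\mathbf E\,e^{\xi U_x(H)}\le\exp\big(\xi(4\Phi(x)+2\sqrt H)\big),\qquad 0\le\xi\le1.\tag{3.2}$$
Expanding one factor $U_x$ gives $\mathbf E[U_x^2e^{U_x/20}]\le CH\,S_2\,\mathbf E\,e^{(\max x+U_x)/10}$. By (3.1) and (3.2), this is at most $CHe^{\Phi(x)}$ when $H$ stays in a bounded interval $[0,H_1]$.

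For a law $\mu$ on configurations, put
$$s(\mu)=\mu(S_3),\qquad\zeta(\mu)=\frac{2(\mu(S_2)-1)}{\eta\,s(\mu)}.$$
Let $\mathcal A$ be the set of laws under which the number and the sizes of the particles are bounded, and which satisfy
$$\mu(e^\Phi)\le e^{2K},\qquad \tfrac12\le s(\mu)\le2K,\qquad|\zeta(\mu)-1|\le\theta .$$
This set is convex. If $X$ has law $\mu\in\mathcal A$, then $u(H)=\mathbf E\,U_X(H)$ is concave. For $H\le H_1$ and $|\xi|\le1/20$,
$$u(H)=H+\tfrac s2(\eta\zeta H-H^2)+O(H^3),\qquad\log\mathbf E\,e^{\xi U_X(H)}\le\xi u(H)+C\xi^2H,\tag{3.3}$$
where $C$ depends on $H_1$.

An *environment* is a family of $N$ independent configurations with laws in $\mathcal A$, of which at most $p$ may then be *frozen*, that is, replaced by deterministic configurations. We write $s,\zeta$ for the parameters of the average of the $N$ laws, and $\varphi$ for the sum of the values of $\Phi$ on the frozen configurations.

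Join particles $x_i,x_j$ of the environment at rate $x_ix_j/N$. Let $Z=(z_1,z_2,\dots)$ be the decreasing sequence of the component masses divided by $\Lambda$.

### 3.2. The coding process

Let $U$ be the process $U_x$ built on all the particles of the environment. Set
$$Y(v)=\eta\delta\big(U(\eta v)-\Lambda v\big),\qquad\tau(r)=\inf\{v\ge0:Y(v)\le-r\}.$$
Fix $h>0$ and declare each particle $i$ a *source*, independently, with probability $1-e^{-hx_i/\Lambda}$.

**Lemma 3.1.** *Define $v_0=\eta\delta h$ and $v_{j+1}=v_j+\eta(\delta h+Y(v_j))$. Given the particles, the sets $A_j=\{i:E_i\le\eta v_jx_i\}$ have the law of the successive balls of radius $j$ around the sources. Moreover, $U_Z(h)$ has the law of $\tau(\delta h)-\eta\delta h$.*

**Proof.** With $H_j=\eta v_j$, the recursion reads $H_0=h/\Lambda$ and $H_{j+1}=h/\Lambda+U(H_j)/N$. So $H_{j+1}-H_j$ is the mass of the last generation divided by $N$. The first claim follows from the lack of memory of the $E_i$.

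The sequence $v_j$ increases to $\tau(\delta h)$, and the total mass reached is $\Lambda(\tau(\delta h)-\eta\delta h)$. On the other hand, a component of mass $\Lambda z$ contains a source with probability $1-e^{-hz}$. So this total mass has the law of $\Lambda U_Z(h)$. ∎

### 3.3. Estimates on the components

Let $\Xi=\sup_{h\ge1}(M_Z(h)-\frac12\sqrt h)$, so that $\Phi(Z)\le1+\Xi$.

**Lemma 3.2.** *There is a constant $C_0$ such that, in every environment,*
$$\mathbf P(U_Z(h)>m)\le e^{\varphi-m/\delta}\quad\text{for }m\ge C_0(1+\sqrt{\delta h}),\qquad\mathbf E\,e^{(\Xi-C_0)/(2\delta)}\le e^\varphi.\tag{3.4}$$
*Consequently $\mathbf E\,e^{r\Phi(Z)}\le C_re^{\varphi/4}$ for each fixed $r$ and $N$ large. If $\varphi\le\ell^2$, then $\Xi\le C_0+1$ w.o.p.*

**Proof.** Put $H=\eta^2\delta h+\eta m$. By Lemma 3.1 and Markov's inequality,
$$\mathbf P(U_Z(h)>m)\le\mathbf P(U(H)>\Lambda m)\le\exp\big(\varphi-\eta N(\eta m-\psi(H))\big),$$
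where $\psi$ can be chosen as follows.

- For $H\ge1$, (3.2) and Jensen's inequality allow $\psi(H)=C_1\sqrt H$.
- For $H\le H_1:=(16C_1^2+1)^2$, (3.3) and the concavity of $u$ allow $\psi(H)=H+C\eta H-cH^2+C/N$.

Since $\eta^3N=1/\delta$, it suffices to show that $\eta m-\psi(H)\ge\eta^2m$.

If $H\le H_1$, this difference equals $cH^2-C\eta H-\eta^2\delta h-C\eta^3\delta$. As $H\ge\eta m$, it is at least $cH^2/4\ge\eta^2m$ when $C_0$ is large.

If $H>H_1$, put $y=\eta m$. Then $H\le y+(y/C_0)^2$, which forces $y\ge16C_1^2$. Hence $C_1\sqrt H\le y/2$ when $C_0\ge4C_1$. This proves the first bound.

Since $M_Z(h)=\mathbf E[U_Z(h)\mid Z]$, integration and Jensen's inequality give
$$\mathbf E\exp\Big(\frac{M_Z(h)-C_0-C_0\sqrt{\delta h}}{2\delta}\Big)\le2e^\varphi .$$
Now use $\Xi\le\max_{j\ge0}\big(M_Z(2^{j+1})-\frac122^{j/2}\big)$ and sum over $j$. The $j$-th term carries a factor at most $\exp(-2^{j/2}/(8\delta))$, which gives the second bound. The last claims follow from the inequalities of Jensen and Markov. ∎

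Let $\sigma=\sum_{c\ge2}z_c^2$.

**Lemma 3.3.** *Suppose that $\varphi\le\ell^2$. Then, w.o.p., for all $v\in[0,2]$,*
$$\big|Y(v)-\tfrac s2v(\zeta-v)\big|\le C\big(\eta v^3+\ell^2\eta\delta+\ell^2\sqrt{\delta v}\big).\tag{3.5}$$
*Moreover, w.o.p.,*
$$z_1=\zeta+O(\theta^2),\qquad z_2\le\ell^5\delta,\qquad\sigma=(2/s+O(\theta))\,\delta,\qquad\Phi(Z)\le1+2\theta.\tag{3.6}$$

**Proof.** Fix $H\le1$ and apply (3.3) with $\xi=\pm\frac1{20}(1+\sqrt{NH})^{-1}$. The contribution of the random configurations to $U(H)$ is within $C\ell^2(1+\sqrt{NH})$ of its mean, except with probability $Ce^{-\ell^2}$. By (3.2), the frozen ones contribute $O(\ell^2)$ w.o.p. A union bound over a grid of mesh $1/N$ and the monotonicity of $U$ give (3.5).

Set $\omega=\ell^2(\eta+\sqrt\delta)$, $\kappa=\sqrt\omega$ and $h=\kappa/\delta$. The process $Y$ has no negative jumps, so $Y(\tau(r))=-r$. Lemma 3.1 and (3.5) then show that, w.o.p.,
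$$U_Z(\delta^2)\in J:=[0,C\ell^4\delta]\cup[\zeta-C\omega,\zeta+C\omega],$$
$$U_Z(jh)=\zeta+\frac{2j\kappa}{s\zeta}+O(\kappa^2)\qquad(j=1,2).$$
By (3.4), the exceptional event contributes a negligible amount to $\mathbf E\,U_Z(jh)$. So the second estimate also holds w.o.p. for the conditional mean $M_Z(jh)$.

We work on $\{\Xi\le C_0+1\}$, where $S_2(Z)\le C$. Suppose that $[z_c,z_c+\delta]$ misses $J$ for some $c$. Given $Z$, with probability at least $\delta^3/4$, the entry $z_c$ is counted in $U_Z(\delta^2)$ and the other entries contribute at most $\delta$. In that case $U_Z(\delta^2)\notin J$. Hence, w.o.p., every $z_c$ is either *small*, meaning $O(\ell^4\delta)$, or *large*, meaning $\zeta+O(\omega)$.

Let $\sigma'$ be the sum of the squares of the small entries. Their contribution to $M_Z(jh)$ is $jh\sigma'(1+O(\kappa\ell^4))$. Each large entry contributes its own value, up to a negligible error. Taking the difference between $j=2$ and $j=1$ gives
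$$\sigma'=\frac{2\delta}{s\zeta}\big(1+O(\kappa\ell^4)\big).$$
Then $M_Z(h)=\zeta+O(\kappa)$ shows that exactly one entry is large. This proves the first three estimates in (3.6).

Finally, $M_Z(h')\le\sqrt{h'}$ for $h'\ge4(C_0+1)^2$, and $M_Z(h')\le z_1+h'\sigma$ for smaller $h'$. This gives the bound on $\Phi(Z)$. ∎

## 4. Convergence of the masses

### 4.1. The critical orbit

**Lemma 4.1.** *At $\beta=\beta_c$, we have $\mu_n\in\mathcal A$ for every $n$.*

**Proof.** By Lemmas 3.2 and 3.3, for $\mu\in\mathcal A$,
$$\mathscr R\mu(e^\Phi)\le3,\qquad\mathscr R\mu(S_r)=\zeta(\mu)^r+O(\theta^2)\quad(r=2,3).$$
So $\mathscr R\mu\in\mathcal A$ as soon as $|\zeta(\mathscr R\mu)-1|\le\theta$. Also, $\zeta(\mathscr R\mu)<0$ if $\zeta(\mu)=1-\theta$, and $\zeta(\mathscr R\mu)>2$ if $\zeta(\mu)=1+\theta$.

For $t\in[1,3/2]$, the law $\mu_0$ satisfies the first two conditions defining $\mathcal A$, and $\zeta(\mu_0)$ goes from $0$ to a large value. By continuity in $t$, there are nested intervals $[t_n^-,t_n^+]$ on which $\mu_0,\dots,\mu_n\in\mathcal A$, with $\zeta(\mu_n)=1\pm\theta$ at $t_n^\pm$. It remains to show that there is no infinite component at $t_n^-$ and that there is one at $t_n^+$.

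*The point $t_n^-$.* Put $u_j=\mu_j(S_2)$. Condition on the level-$j$ component $\mathcal C$ of a vertex and on its weights. This tilts each of the other weights downwards, so the graph outside $\mathcal C$ is dominated by the unconditioned graph. Summing over the edges of level $j+1$ that leave $\mathcal C$ gives
$$\Lambda^2u_{j+1}\le Nu_j\,(1+\Lambda^2u_{j+1}/N).$$
Thus $u_{j+1}\le\eta\delta u_j/(1-u_j)$ if $u_j<1$. Since $u_{n+1}\le1-\theta$, we get $u_{n+2}\le1/4$, and then $u_j/(\eta\delta)^j$ stays bounded. Up to constants, this ratio is the expected size of the component of the origin in $G_j$. So there is no infinite component.

*The point $t_n^+$.* W.o.p., an $(n+1)$-block has a component of mass at least $1+\theta/2$. Recall that $G(N,(1+\epsilon)/N)$ has a component of size $(2+o(1))\epsilon N$ with probability tending to one when $\epsilon\to0$ and $\epsilon^3N\to\infty$ [17]. So an $(n+2)$-block has a component of mass at least $\eta^{-1/2}$ with probability at least $3/4$.

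At the next level, w.o.p. at least half of the children have such a component, and these components all merge. The mass is thereby multiplied by at least $1/(2\eta)$. After boundedly many such steps we reach a level $j_0$ at which a block has a component of mass at least $N$ with probability at least $1-N^{-3}$. Call such a block *good*, and select one such component in it.

Recursively, call a block good if at least $N-1$ of its children are good and the selected components of its good children are pairwise adjacent. Select the component that contains them. At level $j_0+i$ it has mass at least $2^iN$. The probability $q_i$ that a block of this level is not good satisfies
$$q_{i+1}\le(Nq_i)^2+N^2e^{-4^iN},$$
so $q_i\le2^{-i}N^{-3}$. By the Borel–Cantelli lemma, the blocks containing the origin are eventually good. Their selected components are then nested, and their union is infinite. ∎

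Together with Lemma 3.2, this gives $\sup_n\mu_n(e^{r\Phi})\le C_r$ for each fixed $r$.

### 4.2. Linearisation

A *test function* is a symmetric function $F$ of configurations with the following properties:

- it is unchanged when zero entries are added;
- it is of class $C^5$ on each $[0,\infty)^m$, with $\partial_iF=0$ whenever $x_i=0$;
- the norm $\|F\|_\circ=\sup_xe^{-\Phi(x)}\max_{|\mathbf k|\le5}|\partial^{\mathbf k}F(x)|$ is finite.

We write $F'(1)$ for the derivative at $1$ of $F$ restricted to one-particle configurations.

**Lemma 4.2.** *Let $\|F\|_\circ\le1$. Freeze one configuration of an environment at $x$, and put $f(x)=N\,\mathbf EF(Z)$. Then*
$$f=f(\emptyset)+\frac{F'(1)}s\Big(\frac{2S_2}\eta-S_3\Big)+bS_2+R,$$
*where $b$ is a number with $|b|\le C\theta/\eta$, and $R$ is a test function with $\|R\|_\circ\le C\theta$.*

**Proof.** *Step 1: differentiation.* Condition on the other configurations, and pad $Z$ with zeros to a vector whose length is the number of particles. To differentiate in $x_i$, place a mark $i$ on the coordinate $[i]$ that corresponds to the component of particle $i$. Let $z^{b,c}$ be obtained from $z$ by moving the mass and the marks of coordinate $c$ to coordinate $b$. For a permutation-invariant function $g$ of marked vectors, set
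$$\mathcal D_ig(z)=\eta^2\delta\,\partial_{[i]}g(z)+\eta\sum_{c\ne[i]}z_c\big(g(z^{[i],c})-g(z)\big).\tag{4.1}$$
Increasing $x_i$ increases the mass of its component and the rates of the edges at $i$. Therefore $\partial_i\mathbf Eg(Z)=\mathbf E\,\mathcal D_ig(Z)$. In particular, $\partial_if=0$ when $x_i=0$. For an unmarked coordinate $c$,
$$z_c\big(g(z^{b,c})-g(z)\big)=z_c^2\int_0^1(\partial_b-\partial_c)g\big(z+yz_c(e_b-e_c)\big)\,dy.\tag{4.2}$$

*Step 2: derivatives of high order.* Let $|g|_j(z)$ be the largest absolute value of a derivative of order at most $j$, over all markings. Let $|g|_j^*(z)$ be its supremum over the vectors obtained from $z$ by one transfer of mass between two coordinates.

Use (4.2) for the coordinates that are neither marked nor differentiated, and treat the boundedly many others directly. This gives
$$|\mathcal D_ig|_j\le C\eta(1+S_2)\,|g|^*_{j+1}.$$
A transfer raises $\Phi$ to at most $2+5\Phi$. So a product of $k$ operators applied to $F$ is $O(\eta^ke^{C\Phi})$, together with its derivatives of order at most $5-k$.

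We claim that, for $1\le k\le5$,
$$|\mathcal D_{i_1}\cdots\mathcal D_{i_k}F|\le C\eta^k\varrho\,e^{C\Phi},\qquad\varrho(z)=\eta\delta+\max_{c\ge2}z_c+\sum_{c\ge2}z_c^2.$$
Expand the outermost operator by (4.1). The derivative term and the terms with $c\ge2$ satisfy the bound, by the previous estimate and (4.2). There remains the term $c=1$ when $[i_1]\ne1$. For $k=1$, it is $O(\eta z_{[i_1]}e^{C\Phi})$. For $k>1$, apply the induction hypothesis to both parts of the difference, noting that $\varrho$ does not increase when a coordinate is merged into the first one.

For $|\mathbf k|\in\{4,5\}$, we deduce that
$$|\partial^{\mathbf k}f(x)|\le CN\eta^4\,\mathbf E\big[\varrho(Z)e^{C\Phi(Z)}\big]\le\theta e^{\Phi(x)/2}.\tag{4.3}$$
Indeed, if $\Phi(x)\le\ell^2$, then $\varrho(Z)\le C\ell^5\delta$ on the event (3.6), and $N\eta^4\delta=\eta$. The complementary event is handled by Lemma 3.2 and the Cauchy–Schwarz inequality. If $\Phi(x)>\ell^2$, Lemma 3.2 alone suffices.

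*Step 3: Taylor expansion.* Let $c_2,c_3$ be the Taylor coefficients of orders $2$ and $3$ at $0$ of $f$ restricted to one-particle configurations. Put
$$R_0=f-f(\emptyset)-c_2S_2-c_3S_3.$$
Its derivatives of orders $4$ and $5$ satisfy (4.3).

To bound $\partial_i^2R_0$ or $\partial_i^3R_0$, remove the particles $j\ne i$ one at a time. Since $\partial_jR_0=0$ at $x_j=0$, each removal costs at most $x_j^2\theta e^{\Phi/2}$. Then apply Taylor's formula to the remaining particle.

Every other derivative of order $1$, $2$ or $3$ contains some $\partial_j$ exactly once. It vanishes at $x_j=0$, so it is at most $x_j$ times a derivative of the next order. Finally, $R_0$ itself is bounded by removing all the particles.

The polynomial factors that appear are $O(e^{\Phi/2})$ by (3.1). Hence $\|R_0\|_\circ\le C\theta$.

*Step 4: the coefficients.* Let $z$ be the value of $Z$ when $x=\emptyset$. Up to a negligible error, we may assume that (3.6) holds. An additional particle of mass $y$ attaches to each $z_c$ independently with probability $1-e^{-\eta yz_c}$. The conditional mean of $F$ is therefore
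$$\chi(y)=\chi_0(y)+(1-e^{-\eta z_1y})\big(\chi_1(y)-\chi_0(y)\big),$$
where $\chi_1$ and $\chi_0$ are the means given that the particle does, or does not, attach to $z_1$.

We have $\chi_b^{(k)}(0)=\tilde{\mathcal D}^kF(z)$, where $\tilde{\mathcal D}$ is (4.1) with the sum restricted to $c\ge2$. The mark is on coordinate $1$ if $b=1$, and on an extra zero coordinate if $b=0$. On the vectors involved, (4.2) and (3.6) give
$$|\tilde{\mathcal D}g|_0\le C\eta\delta\,|g|_1^*,\qquad|\tilde{\mathcal D}g|_1\le C\eta\delta\ell^5|g|_2^*.$$
Hence $\chi_b^{(k)}(0)=O(\eta^k\delta\theta)$ for $k=2,3$.

Next, $\chi_0(0)=\chi_1(0)$ and $\chi_0'(0)=0$. Removing the small particles as in Step 3 gives $\partial_1F(z)=F'(1)+O(\theta)$. Also $\partial_cF=O(z_c)$ for $c\ge2$. So (4.2) yields
$$\chi_1'(0)=\eta\sigma\,\partial_1F(z)+O(\eta^2\delta+\eta\sigma z_2)=\eta\delta\big(2F'(1)/s+O(\theta)\big).$$
It follows that
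$$\chi''(0)=\eta^2\delta\big(4F'(1)/s+O(\theta)\big),\qquad\chi'''(0)=\eta^3\delta\big(-6F'(1)/s+O(\theta)\big).$$
Multiplying by $N=1/(\eta^3\delta)$ gives $c_2=(2F'(1)/s+O(\theta))/\eta$ and $c_3=-F'(1)/s+O(\theta)$. ∎

### 4.3. Proof of Proposition 2.1

Let $(\mu_n)$ and $(\tilde\mu_n)$ be two orbits of $\mathscr R$ that stay in $\mathcal A$. Put
$$\Delta_n=\mu_n-\tilde\mu_n,\qquad e_n=\sup_{\|F\|_\circ\le1}|\Delta_n(F)|\le2e^{2K}.$$
Replace the $N$ configurations one at a time and apply Lemma 4.2. For $\|F\|_\circ\le1$,
$$\Delta_{n+1}(F)=q_nF'(1)\Big(\frac{2\Delta_n(S_2)}\eta-\Delta_n(S_3)\Big)+O(\theta)\Big(\frac{|\Delta_n(S_2)|}\eta+e_n\Big),$$
where $q_n\in[1/(2K),2]$ does not depend on $F$.

Taking for $F$ a multiple of $S_2$ gives $|\Delta_n(S_2)|\le C\eta(e_n+e_{n+1})$. Comparing a general $F$ with $S_2$ then gives
$$e_{n+1}\le C|\Delta_{n+1}(S_2)|+C\theta(e_n+e_{n+1})\le C\theta\max(e_n,e_{n+1},e_{n+2}).$$
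Hence $\sup_{j\ge n}e_j$ decays geometrically.

By Lemma 4.1, this applies to the critical orbit and its shift. So $\mu_n(F)$ converges for every test function. The $\mu_n$ are tight by (3.1). The test functions $\exp(-\sum_i\phi(x_i))$, with $\phi\ge0$ smooth and compactly supported in $(0,\infty)$, are continuous on $\ell^2_\downarrow$ and determine the law. This proves the convergence. Comparing the critical orbits of two weight laws shows that their limits agree. ∎

## 5. Estimates on the distances

### 5.1. Routes

We consider the step from level $n$ to level $n+1$, so that $Z=X_{n+1}$. The components of level $n$ are called *blobs*. Primes refer to level $n+1$. The norm of a kernel at level $n$ is
$$\|g\|=\big(\mathbf E\,[e^{\Phi(X_n)}\langle|g|^p\rangle]\big)^{1/p}.$$
Note that $\|1\|\le C$ and $|\bar g|\le C\|g\|$.

A kernel has independent copies in the $N$ children. We write $\nu(g)$ for the average of $\langle g\rangle$ over the children.

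We will use the following consequence of Hoeffding's inequality, applied after truncation at $\Phi\le\ell^2$. If independent variables are bounded in absolute value by the values of $S_2$ in the children, then w.o.p. their average is within $\ell^6N^{-1/2}=o(\eta)$ of its mean. In particular, $\nu(1)\le1+C\eta$ w.o.p.

A *route* $\gamma$ from $u$ to $v$ is a sequence of *segments* $(u_1,v_1),\dots,(u_k,v_k)$ such that:

- $u_1=u$ and $v_k=v$;
- $u_i$ and $v_i$ lie in the same blob;
- the pairs $v_i,u_{i+1}$ are joined by distinct edges of level $n+1$, which are part of the route.

Put $|\gamma|=k$ and $g(\gamma)=\sum_ig(u_i,v_i)$. For a nonnegative kernel $D$, let
$$D'(u,v)=\min_\gamma D(\gamma).$$
Splitting a shortest path at its edges of level $n+1$ shows that $(D_{n,j})'=D_{n+1,j}$. We write $\mathrm{hop}(u,v)$ and $\Gamma(u,v)$ for the minimum and the maximum of $|\gamma|$.

Routes are counted with the Mecke formula for Poisson processes [16]. Cut a route at $j$ of its edges. Require $r$ specified pieces to be single segments, weighted by nonnegative kernels $f_1,\dots,f_r$, and leave the other $r'=j+1-r$ pieces unrestricted. Let $W(u,v)$ be the sum of the products of the weights over all sequences of $j$ oriented edges for which such a route exists. Then, conditionally on the children,
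$$\mathbf E\langle W\rangle'\le\eta\delta\,\prod_{i=1}^r\nu(f_i)\;\mathbf E\Big[\Big(\frac{S_2(Z)}{\eta\delta}\Big)^{r'}\Big].\tag{5.1}$$
Indeed, each cut edge contributes $1/N$, each single segment contributes $N\nu(f_i)$, and each unrestricted piece contributes at most $\Lambda^2S_2(Z)$. The normalisation of level $n+1$ contributes $\Lambda^{-2}$.

Adding the $j$ edges raises $\Phi(Z)$ by at most $(j+1)(1+2\Phi(Z))$. So a factor $e^{\Phi(Z)}$ may be inserted on the left of (5.1), at the cost of a factor $C_je^{C_j\Phi(Z)}$ inside the expectation on the right.

Let $f\ge0$ and $P\in\{p,2p\}$. Expand $f(\gamma)^P$ for a maximising route, and cut around the segments that occur in each term. Since $1/(\eta\delta)\le N$, we obtain
$$\mathbf E\big[e^{\Phi(Z)}\langle\max_\gamma f(\gamma)^P\rangle'\big]\le C\sum_{r\le P}\ \sum_{\substack{p_1+\dots+p_r=P\\ p_i\ge1}}N^r\,\mathbf E\Big[e^{C\Phi(Z)}\prod_{i=1}^r\nu(f^{p_i})\Big].\tag{5.2}$$
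For $f=1$ and $P=2p$, the right side is $O(N^{2p})$. The Cauchy–Schwarz inequality then shows that, for any random set $A$ of pairs,
$$\mathbf E\langle\mathbf 1_A\rangle'\text{ negligible}\quad\Longrightarrow\quad\|\Gamma\mathbf 1_A\|'\text{ negligible}.\tag{5.3}$$

### 5.2. The number of blobs on a shortest route

**Lemma 5.1.** *We have $\mathbf E\langle\mathbf 1_{\{\mathrm{hop}\le1/\eta\}}\rangle'\le C\delta$ and $\|\mathrm{hop}\|'\le C\ell^9/\eta$.*

**Proof.** On $\{\nu(1)\le1+C\eta\}$, (5.1) bounds the first quantity by $\eta\delta\sum_{k\le1/\eta}\nu(1)^k\le C\delta$. The complementary event contributes a negligible amount.

For the second bound, choose sources among the blobs as in Lemma 3.1, with $h=\ell^5$. By (3.5), w.o.p. $\delta h+Y(v)\ge cv$ on $[0,3/4]$. So $v_r\ge3/4$ for $r=\lceil C\ell/\eta\rceil$. Moreover, w.o.p.,
$$\frac1N\sum_ix_i^2\,\mathbf 1_{\{E_i>3\eta x_i/4\}}=1+\eta s\Big(\frac\zeta2-\frac34\Big)+o(\eta)\le1-c\eta .$$
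Let $B$ be the ball of radius $r$ around the sources in the graph of blobs. By Lemma 3.1, w.o.p. the squared masses of the blobs outside $B$ sum to at most $(1-c\eta)N$.

Given $B$ and the edges that touch it, the edges outside $B$ are still Poisson. Let $k=\lceil\ell^2/\eta\rceil$ and apply (5.1) to these edges. The pairs joined by a route with $k$ consecutive blobs outside $B$ have expected $\langle\cdot\rangle'$-weight at most $CN(1-c\eta)^{k-2}$, plus a negligible term. This is negligible.

Given the graph, the number of sources in a component of mass $z$ is dominated by a Poisson variable of mean $hz$. Since $z_1\le C$ w.o.p., the components with more than $\ell^6$ sources also have negligible expected weight.

Consider a shortest path of blobs between any other pair. Its visits to the $r$-ball of a given source lie in an interval of at most $2r+1$ blobs. There are at most $\ell^6$ such intervals, and each gap has fewer than $k$ blobs. Hence
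$$\mathrm{hop}\le\ell^6(2r+1)+(\ell^6+1)k\le\ell^9/\eta.$$
We conclude by (5.3). ∎

### 5.3. Sums along routes

The next lemma is the key estimate. It holds for all routes simultaneously, and therefore applies to geodesics although they depend on the kernel.

**Lemma 5.2.** *Let $g$ be a kernel with $\bar g=0$ and $\|g\|\le1$. There is a kernel $R\ge0$ at level $n+1$ with $\|R\|'\le\eta^{-2/3}$ such that every route $\gamma$ from $u$ to $v$ satisfies*
$$|g(\gamma)|\le\eta^{1/3}|\gamma|+R(u,v).$$

**Proof.** Let $T=N^{1/p}\le\eta^{-1/20}$. Put $g_0=g\mathbf 1_{\{|g|\le T\}}$ and $f=|g|\mathbf 1_{\{|g|>T\}}$.

*The large values.* Apply (5.2) to $f$ with $P=p$, and expand each $\nu(f^{p_i})$ as an average over the children. Consider a term that involves $b$ distinct children, and freeze them. Lemma 3.2 bounds the conditional mean of $e^{C\Phi(Z)}$ by $C$ times the product of their factors $e^{\Phi/4}$.

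Suppose that a child occurs $k$ times, with exponents that sum to $Q$. By Hölder's inequality, the product of its factors is at most
$$S_2^{k-1}\langle f^Q\rangle\le S_2^{k-1}\,T^{Q-p}\langle|g|^p\rangle .$$
By independence, the term has expectation at most $CT^{p-bp}=CN^{1-b}$. There are at most $CN^b$ such terms, each with coefficient $N^rN^{-r}=1$. Therefore
$$\|\max_\gamma f(\gamma)\|'\le CT.$$

*The bounded values.* Since $\bar g=0$, we have $|\mathbf E\langle g_0\rangle|\le T^{1-p}=T/N$. So, w.o.p., $|\nu(g_0)|\le T\eta$ and $\nu(1)\le1+C\eta$. On this event, with $\xi=\sqrt\eta/T$,
$$\nu(e^{\pm\xi g_0})\le\nu(1)+\xi|\nu(g_0)|+\xi^2T^2\nu(1)\le e^{C_2\eta}.$$
Cut the routes at all their edges. On the same event, (5.1) gives, conditionally on the children,
$$\mathbf E\Big\langle\sum_\gamma e^{\pm\xi g_0(\gamma)-2C_2\eta|\gamma|}\Big\rangle'\le\eta\delta\sum_{k\ge1}e^{-C_2\eta k}\le1.$$
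Put
$$R_0=\max_\gamma\big(|g_0(\gamma)|-2C_2T\sqrt\eta\,|\gamma|\big)_+.$$
Since $y^p\le p!\,e^y$ for $y\ge0$, the conditional mean of $\langle R_0^p\rangle'$ is at most $C\xi^{-p}$ on this event. When the event fails, or when $\Phi(Z)>2$, we use $R_0\le T\Gamma$ and (5.3). Hence $\|R_0\|'\le CT/\sqrt\eta$.

Take $R=R_0+\max_\gamma f(\gamma)$. The lemma follows from $T\le\eta^{-1/20}$. ∎

### 5.4. The contraction

Call a nonnegative kernel $D$ *admissible* if $\bar D=1$ and $\|D\|\le\ell^{10}$. Let $\rho(D)$ be the mean of $D'$, and put $\mathcal TD=D'/\rho(D)$.

**Proposition 5.3.** *If $D$ is admissible, then so is $\mathcal TD$, and*
$$\frac1{2\eta}\le\rho(D)\le\frac{C\ell^9}\eta.$$
*If $\tilde D$ is also admissible, then*
$$\|\mathcal TD-\mathcal T\tilde D\|'+\eta\,|\rho(D)-\rho(\tilde D)|\le\tfrac12\|D-\tilde D\|.$$

**Proof.** Apply Lemma 5.2 to a multiple of $D-1$. There is a kernel $R_D$ with $\|R_D\|'\le\eta^{-3/4}$ such that, for every route,
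$$\tfrac34|\gamma|-R_D\le D(\gamma)\le\tfrac54|\gamma|+R_D.\tag{5.4}$$
The same inequalities therefore hold with $\mathrm{hop}$ and $D'$ in place of $|\gamma|$ and $D(\gamma)$.

By Lemma 5.1, $\|D'\|'\le C\ell^9/\eta$ and the mean of $\mathrm{hop}$ is at least $(1-C\delta)/\eta$. This gives the bounds on $\rho(D)$ and shows that $\mathcal TD$ is admissible.

Let $\gamma$ and $\tilde\gamma$ be minimising routes for $D$ and $\tilde D$. By (5.4), both have at most $2\,\mathrm{hop}+3R_D+3R_{\tilde D}$ segments. The kernel $g=D-\tilde D$ has mean zero, and
$$g(\gamma)\le D'-\tilde D'\le g(\tilde\gamma).$$
If $\|g\|>0$, Lemma 5.2 applied to $g/\|g\|$ yields
$$\|D'-\tilde D'\|'\le\|g\|\Big(\eta^{1/3}\,\|2\,\mathrm{hop}+3R_D+3R_{\tilde D}\|'+\eta^{-2/3}\Big)\le C\ell^9\eta^{-2/3}\|g\|.$$
The same bound, with a larger constant, holds for $|\rho(D)-\rho(\tilde D)|$. After normalisation, the left side of the claimed inequality is at most $C\ell^{19}\eta^{1/3}\|g\|$. ∎

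**Proof of Theorem 2.2.** For every $j$, the kernel $D_{j,j}\equiv1$ is admissible, and
$$D_{n,j}/\lambda_{n,j}=\mathcal T^{\,n-j}D_{j,j}.$$
So all these kernels are admissible. At level $n-k$, the kernels $D_{n-k,0}/\lambda_{n-k}$ and $1$ differ by at most $2\ell^{10}$ in norm. Apply Proposition 5.3 $k$ times. ∎

## 6. Limit theorems

In this section $N$ is fixed, and $C_N$ denotes a constant that may depend on $N$. We write $\hat D_n=D_{n,0}/\lambda_n$. Since $\lambda_n\to\infty$, the difference $1/\lambda_n$ between $\hat D_n$ and $d_{\rm gr}/\lambda_n$ plays no role in the limit.

### 6.1. Convergence at a fixed depth

Given $G_n$, let $u_{i,1},u_{i,2},\dots$ be independent samples from the normalised measure on $\mathcal C^n_i$.

**Lemma 6.1.** *Under $\mu_*$, the masses are almost surely positive and distinct. For fixed $k$, the numbers $\lambda_{n,n-k}$ converge, and the arrays $\big(D_{n,n-k}(u_{i,r},u_{i,r'})\big)_{i,r,r'}$ converge in law jointly with $X_n$. The limits depend only on $k$, $N$, $a$ and $\mu_*$.*

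**Proof.** Here we call blobs the components of level $n-k$. Index them by their block, among the $N^k$ blocks of that level, and by their rank in it. By Proposition 2.1 and Skorokhod's theorem, we may assume that their masses $x^n_b$ converge almost surely in $\ell^2$.

Two blobs are adjacent with probability $1-\exp(-q_{bb'}x_b^nx_{b'}^n)$, where $q_{bb'}\le1$ does not depend on $n$. We realise these graphs, for all $n\le\infty$, with the same exponential variables. Let $I_J$ be the set of blobs of rank at most $J$. For fixed $J$, the graph on $I_J$ is almost surely eventually equal to the limiting one.

Fix $J_0$, and let $M^n$ be the total mass of the components that meet $I_{J_0}$. These variables are tight by Lemma 3.2. Restricting to $I_J$ and letting $J\to\infty$ shows that $M^\infty$ is finite.

Let $b\notin I_J$, with $J\ge J_0$, and condition on the graph without $b$. On $\{M^n\le M\}$, the blob $b$ is connected to $I_{J_0}$ with probability at most $Mx_b^n$. It lies on a self-avoiding path between two blobs of $I_{J_0}$ with probability at most $(Mx^n_b)^2$, since this requires two edges. The tails $\sum_{b\notin I_J}(x_b^n)^2$ tend to zero as $J\to\infty$, uniformly in $n$. It follows that:

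- the distance between two given blobs, finite or not, equals its limiting value with probability tending to one;
- the mass measure on the component of a given blob converges in total variation, in probability.

Finally, consider the components that avoid $I_{J_0}$. By counting paths, the conditional expectation of the sum of their squared masses is at most $2\sum_{b\notin I_{J_0}}(x_b^n)^2$ once this bound is at most $1$. So the ranked masses converge in $\ell^2$, and the measure on pairs of blobs defined by $\langle\cdot\rangle$ converges in total variation, both in probability.

Proposition 5.3 bounds $\mathbf E\langle D_{n,n-k}^p\rangle$ uniformly in $n$. By Hölder's inequality and uniform integrability, $\lambda_{n,n-k}$ converges.

The component masses of the limiting graph, divided by $\Lambda^k$, have law $\mu_*$. So, under $\mu_*$, the total mass $S_1$ has the law of $\Lambda^{-k}$ times the sum of $N^k$ independent copies of itself. Since $N>\Lambda$ and $\mu_*(S_2)\ge1$, the law of large numbers forces $S_1=\infty$ almost surely. In particular, all the masses are positive.

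To exclude ties, take $k=1$ and two blobs $b,b'$. Condition on the component of $b'$, assumed not to contain $b$, and on the rest of the graph without $b$. Let $(y_c)$ be the component masses of that rest. Then $\sum y_c=\infty$ and $y_c\to0$. The component of $b$ has mass $x_b+\sum_cy_c\epsilon_c$, with independent Bernoulli variables $\epsilon_c$ of parameters $1-e^{-x_by_c/N}$. By Lévy's theorem, a convergent series of independent discrete variables has no atom if the product of their largest atoms vanishes. This is the case here, so ties have probability zero.

The $i$-th largest component therefore converges to the $i$-th largest limiting one, and the arrays converge. ∎

### 6.2. Tightness

Put $q=p/2$. The diameter of a connected set of vertices is measured by counting the vertices on shortest paths inside it, up to a constant normalisation.

**Lemma 6.2.** *Let finitely many blobs have masses $x_b$ and diameters $\mathsf d_b$, with $\sum x_b^2\le1/2$. Join them independently at rates at most $x_bx_{b'}$. Then*
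$$\mathbf E\sum_{\text{components}}\operatorname{diam}^q\le C\sum_b\mathsf d_b^q.$$

**Proof.** Root each component at a heaviest blob. A self-avoiding chain $b_0,\dots,b_j$ starting at the root has length at most $2\max_l(l+1)^2\mathsf d_{b_l}$. So $\operatorname{diam}^q$ is at most $4^q$ times the sum of $(l+1)^{2q}\mathsf d_{b_l}^q$ over the chains $b_0,\dots,b_l$ from the root.

For a given blob $b$ and $l\ge1$, the expected number of chains with $l$ edges from $b$ to a blob at least as heavy is at most
$$\Big(\sum_{b'}x_{b'}^2\Big)^{l-1}x_b\sum_{x_{b'}\ge x_b}x_{b'}\le2^{-l}.$$
Sum over $l$ and $b$. ∎

**Lemma 6.3.** *For the distance $\hat D_n$, the quantities $V_n=\mathbf E\sum_i\operatorname{diam}(\mathcal C_i^n)^q$ are bounded. Moreover, for every $\epsilon>0$ there is $c_\epsilon>0$ such that, for all large $n$, with probability at least $1-\epsilon$, every ball of radius $\epsilon$ in every $\mathcal C^n_i$ has mass at least $\min(c_\epsilon,\mathbf m^n_i(\mathcal C^n_i))$.*

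**Proof.** Fix $k$, and call blobs the components of level $n-k$, with the masses of that level. Let $\Sigma$ be the sum of the values of $\Phi$ over the $N^k$ blocks, and put
$$x_*=\big(4(\Sigma+N^k)\big)^{-2}.$$
Call a blob *light* if its mass is at most $x_*$, and *heavy* otherwise. By (3.1), the squared masses of the light blobs sum to at most $1/2$.

A *patch* is either a heavy blob or a component of the graph restricted to the light blobs. Let $\Theta$ be the sum of the $q$-th powers of the diameters of the patches, divided by $\lambda_n^q$. By Lemma 6.2 and Proposition 5.3,
$$\mathbf E\,\Theta\le CN^k(2\eta)^{kq}\,V_{n-k}.\tag{6.1}$$
Our choice of $p$ ensures that $N(2\eta)^q\le CN^{-9}$.

A component of $G_n$ is either a single light patch, or each of its light patches is adjacent to a heavy blob. In the second case, let $\vartheta$ be the largest normalised diameter of a patch in it. Every vertex of the component is then within $2\vartheta$ of all the vertices of some heavy blob.

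Take $k=1$. For $u,v$ in such a component, choose heavy blobs in this way and average over their vertices $u',v'$. This gives
$$\hat D_n(u,v)^q\le C\vartheta^q+C\Lambda^2x_*^{-2}\sum_{u',v'}m_{u'}m_{v'}\hat D_n(u',v')^q,$$
where the sum may be extended to the whole component. Summing over the components, we get
$$V_n\le C\,\mathbf E\,\Theta+C\Lambda^2\,\mathbf E\big[x_*^{-2}\langle\hat D_n^q\rangle\big].$$
By the Cauchy–Schwarz inequality and the admissibility of $\hat D_n$, the last term is at most $C_N$. With (6.1), this gives $V_n\le\frac12V_{n-1}+C_N$. So $V_n$ is bounded.

By (6.1), we can now choose $k$ such that $\Theta^{1/q}\le\epsilon/2$ with probability at least $1-\epsilon/2$, for all $n\ge k$. On this event, each ball of radius $\epsilon$ contains either its whole component or a heavy blob. A heavy blob has mass at least $x_*\Lambda^{-k}$ at level $n$, and $1/x_*$ is tight. ∎

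The next lemma shows that the limit is not degenerate.

**Lemma 6.4.** *Let $\pi_n(r)=\mathbf E\big[e^{\Phi(X_n)}\langle\mathbf 1_{\{\hat D_n\le r\}}\rangle\big]$. Then $\sup_n\pi_n(r)\to0$ as $r\to0$.*

**Proof.** Let $r_0=\ell^{-10}$. We have $\pi_0(r_0)=0$. If $\hat D_{n+1}\le r_0$, then $(\hat D_n)'\le1/(4\eta)$. By (5.4), either $\mathrm{hop}\le1/\eta$ or $R_{\hat D_n}\ge1/(2\eta)$. So Lemma 5.1 and Markov's inequality give $\pi_n(r_0)\le C(\delta+\eta)$ for all $n$.

Let $r\le r_0$ and $f=\mathbf 1_{\{\hat D_n\le r\}}$. Put $\rho_+=\ell^{10}/\eta$. If $\hat D_{n+1}\le r/\rho_+$, then $f=1$ on every segment of a minimising route. Apply (5.1) to the routes with one segment, and to the first two segments of the longer routes. Then freeze the children involved and use Lemma 3.2. This gives
$$\pi_{n+1}(r/\rho_+)\le C\,\mathbf E\big[e^{C\Phi(Z)}(\eta\delta\,\nu(f)+\nu(f)^2)\big]\le C\big(\eta\delta+N^{-1}+\pi_n(r)\big)\pi_n(r)\le\tfrac12\pi_n(r).$$
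By induction, $\pi_n(r_0\rho_+^{-j})\le2^{-j}$ for all $n$ and $j$. ∎

### 6.3. Proofs of Theorems 2.3 and 2.4

**Proof of Theorem 2.3.** We have $\lambda_{n+1}/\lambda_n=\rho(\hat D_n)$. By Proposition 5.3 and the proof of Theorem 2.2,
$$\Big|\frac{\lambda_{n+1}}{\lambda_n}-\frac{\lambda_{n+1,n-k}}{\lambda_{n,n-k}}\Big|\le C_N2^{-k}.$$
For fixed $k$, the second ratio converges by Lemma 6.1, and its limit does not depend on the weights. So the first ratio is a Cauchy sequence, and its limit does not depend on the weights either. The bounds on $\rho$ come from Proposition 5.3. ∎

**Proof of Theorem 2.4.** Fix $i$. By Proposition 2.1 and Lemma 6.1, the mass of $\mathcal C^n_i$ converges in law to a positive variable. By Lemma 6.3, its diameter is tight. The lower bound on the masses of balls makes its covering numbers tight at every radius. The compactness criterion of [1] (bounded diameters, masses and covering numbers) then gives tightness in $\mathbb G^{\mathbb N^*}$. The lower bound passes to subsequential limits, so their measures have full support.

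By Theorem 2.2 and Markov's inequality, for $\epsilon,y>0$ and $r\ne r'$,
$$\mathbf P\Big(\mathbf m^n_i(\mathcal C^n_i)\ge y,\ \Big|\hat D_n-\frac{D_{n,n-k}}{\lambda_{n,n-k}}\Big|(u_{i,r},u_{i,r'})>\epsilon\Big)\le\frac{C_N2^{-kp}}{y^2\epsilon^p}.$$
Let $n\to\infty$ using Lemma 6.1, and then let $k\to\infty$. We find that the masses and the arrays of distances between sampled points converge jointly in law, and that the limit does not depend on the weights.

A compact metric space with a non-zero measure of full support is almost surely determined by its total mass and by the array of distances between infinitely many sampled points. This is Gromov's reconstruction theorem; see [12]. So all subsequential limits have the same law, which proves the convergence.

Finally, Lemma 6.4 and the portmanteau theorem show that two independent samples from $\mathbf m_i$ are almost surely at positive distance. Hence $\mathbf m_i$ has no atom. ∎
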